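\documentclass[journal]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PG}{\mathbb P}
\newcommand{\Abl}{\widetilde\Gamma^{\mathrm{Abl}}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}

\title{Separating Algebraic Matroids from Their Duals in Every Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a field of characteristic zero, the dual of an algebraic matroid is again
algebraic.  We prove that no other field has this property.  For every prime
$p$ we construct a matroid that is algebraic over every field of characteristic
$p$ and whose dual is not algebraic over any field.  The obstruction comes from
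a law for additive maps between Abelian groups.  The law is equivalent to its
transpose, but the equivalence breaks when the maps may be nonlinear.  We choose
the law so that its transpose holds for arbitrary functions, while the law
itself fails for a polynomial map of degree $p$.  Lifting the law with error
terms shows, in addition, that our matroid violates a linear inequality valid on
the Abelian entropy cone.
\end{abstract}

\begin{IEEEkeywords}
algebraic matroid, matroid duality, group configuration, Abelian entropy cone,
linear rank inequality.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}
Let $K\subseteq L$ be fields and let $(z_e)_{e\in E}$ be a finite family in $L$.
The function
\[
  r(S)=\operatorname{trdeg}_K K(z_e:e\in S),\qquad S\subseteq E,
\]
is the rank function of a matroid.  Matroids of this form are called
\emph{algebraic over $K$}.  The dual $M^*$ of a matroid $M$ with rank function
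$r$ has rank function
\begin{equation}\label{eq:dual}
  r^*(S)=|S|+r(E\setminus S)-r(E).
\end{equation}
The dual of a linear matroid is linear, since it is represented by the
orthogonal code.  Whether the dual of an algebraic matroid is algebraic is one
of the oldest questions about this class; see \cite{Welsh} and
\cite[Sec.~6.7]{Oxley}.

The question can be asked separately for each field.  In characteristic zero,
derivations turn an algebraic representation into a linear one, and the answer
is positive \cite{Ingleton,Oxley}.  We show that it is negative for all other
fields.

\begin{theorem}[Main theorem]\label{thm:main}
For every prime $p$ there is a matroid $M_p$ with the following properties.
\begin{enumerate}
\item[(a)] $M_p$ is algebraic over every field of characteristic $p$.  It is
represented by polynomials over $\F_p$ of degree at most $p$.
\item[(b)] $M_p^*$ is not algebraic over any field.
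\item[(c)] The rank functions of $M_p$ and $M_p^*$ both lie outside the Abelian
entropy cone.
\end{enumerate}
Consequently, the class of matroids algebraic over a field $K$ is closed under
duality if and only if $K$ has characteristic zero.
\end{theorem}

The first non-algebraic matroid was found by Ingleton and Main
\cite{IngletonMain}.  Their argument also excludes the dual of the Tic-Tac-Toe
matroid, which therefore became the standard candidate for a counterexample
\cite{AlfterHochstattler}.  The difficulty is to produce an algebraic
representation that is far enough from linear.  The usual examples in positive
characteristic come from endomorphisms of one-dimensional algebraic groups, and
Bollen, Cartwright, and Draisma showed that all of these have algebraic duals
\cite{BCD}.

The entropic version of the question has a negative answer.  Kaced proved that
almost-entropic polymatroids are not closed under duality \cite{Kaced}, and
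Csirmaz obtained a matroid example \cite{Csirmaz}.  Algebraic matroids are almost
entropic \cite{Matus}, but those constructions do not supply algebraic
representations.

We also recall a recent preprint of Larson and Le \cite{LarsonLe} announcing a
small algebraic matroid, in one particular characteristic, whose dual is not
algebraic.  We have not been able to consult it, so this description is from
memory, and nothing below depends on it.  We claim no priority for the existence
of a counterexample over some field.  The contribution of
Theorem~\ref{thm:main} is the answer for every field.

The plan of the proof comes from Khazaei's separation of the Abelian and
homomorphic entropy cones \cite{Khazaei}.  He takes the order dual of an identity
of P\'alfy and Szab\'o \cite{PalfySzabo}, which is a law of Abelian subgroup
lattices, and shows that errors in its hypotheses propagate only linearly.  He
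then builds a class-two $2$-group in which every hypothesis holds exactly and
the conclusion fails by one bit.

We keep that plan and add an asymmetry.  For each $p$ we find an Abelian law
whose two dual forms behave differently beyond the Abelian setting.  One form
survives for arbitrary functions, and hence for algebraic ones.  The other is
violated by a polynomial map, with exact hypotheses and a failure of rank one.
The degree of this map is $p$, in line with the $p$-groups of class $p$ that
Paajanen used to violate Ingleton's inequality \cite{Paajanen}.

Section~\ref{sec:coordinates} puts additive coordinates on projective
geometries.  It uses a theorem of Evans and Hrushovski, the only substantial
outside result that we need.  Section~\ref{sec:law} turns the law into an
obstruction, and Section~\ref{sec:witness} constructs the witness.

\section{Algebraic Representations of Projective Geometries}\label{sec:coordinates}
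Passing to algebraic closures does not change transcendence degrees, so in this
section $K\subseteq L$ are algebraically closed.  We write $\acl(X)$ for the
algebraic closure of $K(X)$ in $L$, and $x\sim y$ when $\acl(x)=\acl(y)$.

For a finite-dimensional $\F_p$-space $Z$, let $\PG(Z)$ be the set of its
one-dimensional subspaces, with the usual matroid structure.  The point spanned
by $v$ is $[v]$.  We use the same notation for an integer vector that is nonzero
modulo $p$.

Fix $n\ge3$.  We say that $v\in\Z^n$ is \emph{constructed} from the pairs
$(u_1,u_2)$ and $(u_3,u_4)$ if
\begin{itemize}
\item some coordinate of $v$ equals $1$;
\item $v\in(\Z u_1+\Z u_2)\cap(\Z u_3+\Z u_4)$;
\item the two pairs span distinct lines of $\PG(\F_p^n)$.
\end{itemize}

\begin{lemma}[Generation]\label{lem:generation}
Starting from the vectors $e_i$ and $e_1-e_i$, finitely many such steps construct
$e_1-pe_2$ and a representative of every point of $\PG(\F_p^n)$.
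\end{lemma}
\begin{proof}
For distinct $i,j\ge2$, construct $e_i-e_j$ from $(e_i,e_j)$ and
$(e_1-e_i,e_1-e_j)$.  All differences are now available up to sign, and the signs
of the $u$'s are immaterial.

Let $i,j,k$ be distinct, and suppose that $e_i-me_j$ is available.  Construct in
turn
\begin{itemize}
\item $e_i-me_k$ from $(e_i-me_j,\,e_j-e_k)$ and $(e_i,e_k)$;
\item $e_i-e_j-me_k$ from $(e_i-me_k,\,e_j)$ and $(e_i-e_j,\,e_k)$;
\item $e_i-(m+1)e_j$ from $(e_i-e_j-me_k,\,e_j-e_k)$ and $(e_i,e_j)$.
\end{itemize}
In each step the second vector of the first pair lies off the second line.  Thus
$e_i-me_j$ is available for all $m\ge0$.

Every point has a representative $v=e_i-\sum_{j\ne i}m_je_j$ with $m_j\ge0$.  If
two coefficients $m_j,m_k$ are nonzero, then $v$ is constructed from
$(v+m_je_j,e_j)$ and $(v+m_ke_k,e_k)$.  Induction on the number of nonzero
coefficients finishes the proof.
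\end{proof}

The six points $[e_i]$ and $[e_i-e_j]$ of $\PG(\F_p^3)$ form the matroid
$M(K_4)$.  Its algebraic representations are described by the following form of
the group configuration theorem.

\begin{theorem}[Evans--Hrushovski \cite{EH}]\label{thm:EH}
Suppose that $z_1,z_2,z_3,z_{12},z_{13},z_{23}\in L$ represent $M(K_4)$ over $K$,
with three-point lines $\{z_i,z_j,z_{ij}\}$ and $\{z_{12},z_{13},z_{23}\}$.  Then
there are a connected one-dimensional algebraic group $G$ over $K$ and
independent generic points $g_1,g_2,g_3\in G(L)$ such that $z_i\sim g_i$ and
$z_{ij}\sim g_i-g_j$.
\end{theorem}

Such a group is $\mathbb G_a$, $\mathbb G_m$, or an elliptic curve.  In
particular, it is commutative.

\begin{lemma}[Additive coordinates]\label{lem:coordinates}
Let $Z$ be an $\F_p$-space of dimension $n\ge3$, and let $(z_\pi)_{\pi\in\PG(Z)}$
represent $\PG(Z)$ over $K$.  Then $K$ has characteristic $p$, and there is an
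$\F_p$-linear map $a:Z\to L$ with $a(v)\sim z_{[v]}$ for all $v\ne0$.
\end{lemma}
\begin{proof}
Identify $Z$ with $\F_p^n$.  Suppose first that $g_1,\ldots,g_n$ are independent
generic points of a connected one-dimensional group over $K$, and that
\begin{equation}\label{eq:good}
  v\cdot g\sim z_{[v]}
\end{equation}
holds for the vectors $v=e_i$ and $v=e_1-e_i$.  We claim that \eqref{eq:good} then
holds for all vectors of Lemma~\ref{lem:generation}.  Indeed, let $v$ be
constructed from vectors $u_1,\ldots,u_4$ that satisfy \eqref{eq:good}.  Both
$v\cdot g$ and $z_{[v]}$ are rational over the field
\[
  \acl(z_{[u_1]},z_{[u_2]})\cap\acl(z_{[u_3]},z_{[u_4]}),
\]
whose transcendence degree is at most $2+2-3=1$.  Neither is algebraic over $K$,
because $v$ has a coordinate equal to $1$.  This proves the claim.

Apply Theorem~\ref{thm:EH} in the plane spanned by $e_1,e_2,e_i$, where $i\ge3$.
The claim, used in that plane, gives $g_1-pg_2\sim g_1$.  Hence $pg_2$ is
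algebraic over $K(g_1)$ as well as over $K(g_2)$, and so over $K$.  Multiplication
by $p$ is therefore constant on the group.  This happens only for $\mathbb G_a$
in characteristic $p$.

It remains to match the coordinates of the different planes.  Let $y_1,y_2,y_3$
be the coordinates for $i=3$, and let $y_1',y_2',y_i'$ be those for some $i\ge4$.
Then
\[
  y_1\sim y_1',\qquad y_2\sim y_2',\qquad y_1-y_2\sim y_1'-y_2'.
\]
The loci $C_1,C_2\subset\mathbb G_a^2$ of $(y_1,y_1')$ and $(y_2,y_2')$ over $K$
are irreducible curves, and the closure of $C_1-C_2$ is again an irreducible
curve.  It equals $C_1-c$ for every $c\in C_2$.  Thus the stabilizer $\Gamma$ of
$C_1$ contains $C_2-C_2$.  It follows that $\Gamma$ has dimension one and that
$C_1$ and $C_2$ are cosets of $\Gamma$.

After adding constants to $y_1'$ and $y_2'$, we may assume $C_1=C_2=\Gamma$.  Both
projections of $\Gamma$ are onto and have finite kernel.  Choose $y_i$ with
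$(y_i,y_i')\in\Gamma$.  Then $(y_1-y_i,\,y_1'-y_i')\in\Gamma$, so
$y_i\sim z_{[e_i]}$ and $y_1-y_i\sim z_{[e_1-e_i]}$.  The claim now applies to
$y_1,\ldots,y_n$, and we take $a(v)=v\cdot y$.
\end{proof}

\section{From an Additive Law to an Obstruction}\label{sec:law}
We first state the law and choose the instances that we need.  We then show that
a matroid violating one of them is not algebraic, and that it is far from every
Abelian entropy vector.

\subsection{The law and its transpose}
A \emph{test system} consists of $\F_p$-spaces $V,W$ of finite dimension at least
three, a finite set $I$ with a distinguished index $0$, and nonzero elements
$w_k\in W$ and $\lambda_k\in V^*$ for $k\in I$, such that
\begin{equation}\label{eq:dependency}
  w_0\otimes\lambda_0\in\operatorname{span}\{w_k\otimes\lambda_k:k\ne0\}.
\end{equation}
Put $H_k=\ker\lambda_k$.  For $\F_p$-spaces $T,T'$ and an additive map
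$\theta:W\otimes T'\to V\otimes T$, define
\begin{equation}\label{eq:thetak}
  \theta_k(u)=(\lambda_k\otimes1)\,\theta(w_k\otimes u),\qquad u\in T'.
\end{equation}
By \eqref{eq:dependency}, $\theta_0$ is a linear combination of the other
$\theta_k$.  This gives the law: if the $\lambda_k$-component of $\theta$ is
constant in the direction $w_k$ for every $k\ne0$, then the same holds for $k=0$.

Condition \eqref{eq:dependency} is symmetric in $W$ and $V^*$.  Hence additive
maps also obey the transposed law, in which the $\lambda_k$ are the directions
and the $w_k$ select the components.  We shall ask for more.

For an $\F_p$-space $G$ and $g\in G$, let $\lambda\otimes g\in\Hom(V,G)$ be the map
$v\mapsto\lambda(v)g$.  Call a test system \emph{rigid} if the following holds
for all $\F_p$-spaces $G,G'$ and all families of arbitrary functions
\[
  \Psi_w:\Hom(V,G)\to G',\qquad w\in W,
\]
that depend linearly on $w$.  If $\Psi_{w_k}$ is invariant under translation by
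$\lambda_k\otimes G$ for every $k\ne0$, then $\Psi_{w_0}$ is invariant under
translation by $\lambda_0\otimes G$.

Finally, a matroid $N$ on the disjoint union $\PG(V)\sqcup\PG(W)$
\emph{violates} the test system if
\begin{enumerate}
\item[(N1)] its restrictions to $\PG(V)$ and $\PG(W)$ are the projective
geometries, and $\PG(V)$ spans $N$;
\item[(N2)] the element $[w_k]$ lies in the closure of $\PG(H_k)$ for every
$k\ne0$, but not for $k=0$.
\end{enumerate}

\subsection{A rigid test system for every prime}\label{sec:systems}
In both systems below, $V=V_0\oplus W$ and every $\lambda_k$ vanishes on the
second summand.  That summand serves only to make the map of
Section~\ref{sec:witness} injective.  To prove rigidity we may restrict the
functions $\Psi_w$ to each coset of $\Hom(V_0,G)$, so we may assume $V=V_0$.

\emph{The case $p=2$.}  Let $W=\F_2^4$ and $I=\{1,2,3\}^2$, with distinguished
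index $(1,3)$.  The vectors $w_{ij}$ are listed in Table~\ref{tab:two}.  They
satisfy
\begin{equation}\label{eq:kirchhoff}
  \sum_j w_{ij}=0\ \text{ for each }i,\qquad
  \sum_i w_{ij}=0\ \text{ for each }j.
\end{equation}
Let $V_0=\F_2^6$, with coordinate functionals
$\rho_1,\rho_2,\rho_3,\gamma_1,\gamma_2,\gamma_3$, and put
$\lambda_{ij}=\rho_i+\gamma_j$.  Equation \eqref{eq:kirchhoff} gives
$\sum_{i,j}w_{ij}\otimes\lambda_{ij}=0$, which proves \eqref{eq:dependency}.

\begin{lemma}\label{lem:rigid-two}
The system for $p=2$ is rigid.
\end{lemma}
\begin{proof}
For all $x$ and $g$, linearity in $w$ and \eqref{eq:kirchhoff} give
\[
 \sum_{i,j}\bigl(\Psi_{w_{ij}}(x+\rho_i\otimes g)
                +\Psi_{w_{ij}}(x+\gamma_j\otimes g)\bigr)=0.
\]
The two arguments in the term $(i,j)$ differ by $\lambda_{ij}\otimes g$.  Eight
terms vanish by hypothesis, so the ninth vanishes too.  As $x$ and $g$ are
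arbitrary, this is the required invariance.
\end{proof}

\emph{The case of odd $p$.}  Let $W=\F_p^3$ and $I=\PG(W)$.  For each $k$ let $w_k$
be the representative whose first nonzero coordinate is $1$, and let
$w_0=(1,0,0)$.  Let $V_0$ be the space of forms of degree $p-1$ in three
variables, and let $\lambda_k$ be evaluation at $w_k$.

Consider the sum of $w_k\otimes\lambda_k$ over the $p^2$ vectors $w_k=(1,i,j)$.
Each of its entries is the sum over $\F_p^2$ of a polynomial in $(i,j)$ of degree
at most $p$.  Such a sum vanishes, because $p<2(p-1)$.  This proves
\eqref{eq:dependency}.

\begin{lemma}\label{lem:rigid-odd}
The system for odd $p$ is rigid.
\end{lemma}
\begin{proof}
We first note that, for every line $\ell$ of $\PG(W)$,
\begin{equation}\label{eq:span}
  \{\lambda_k:k\ne0,\ [w_k]\notin\ell\}\quad\text{spans }V_0^*.
\end{equation}
Indeed, a nonzero form of degree $p-1$ gives a nonzero polynomial of degree at
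most $p-1$ on the affine plane complementary to $\ell$.  It has at most $p(p-1)$
zeros there, so it is nonzero at some point other than $[w_0]$.

Write $\Delta_hF(x)=F(x+h)-F(x)$.  We claim that
\begin{equation}\label{eq:third}
  \Delta_h\Delta_{h'}\Delta_{h''}\Psi_w=0
\end{equation}
for all $w,h,h',h''$.  Let $i,j,k\ne0$ be noncollinear, and let $h,h',h''$ lie in
$\lambda_i\otimes G$, $\lambda_j\otimes G$, $\lambda_k\otimes G$, respectively.
Difference operators commute, so \eqref{eq:third} holds for $w=w_i,w_j,w_k$.  By
linearity it holds for every $w$.

For a fixed function $F$, the elements $h$ with $\Delta_hF=0$ form a subgroup.
Applying \eqref{eq:span} to the line through $[w_j]$ and $[w_k]$, we may
therefore take $h$ arbitrary whenever $j\ne k$.  Applying it to any line through
$[w_k]$, we may take $h'$ arbitrary as well.  A third application frees $h''$ and
proves the claim.

By \eqref{eq:third}, the second difference
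$B_w(h,h')=\Delta_h\Delta_{h'}\Psi_w$ is a constant, and it is additive in each of
$h$ and $h'$.  Fix $x$.  We have
\[
 \Delta_{h+h'}\Psi_w(x)=\Delta_h\Psi_w(x)+\Delta_{h'}\Psi_w(x)+B_w(h,h'),
\]
and $B_w(-h,-h')=B_w(h,h')$.  Hence
\[
  A_w(h)=\Psi_w(x+h)-\Psi_w(x-h)
\]
is additive in $h$.  For each $g\in G$, the map
$(w,\lambda)\mapsto A_w(\lambda\otimes g)$ is then bilinear.  It vanishes at
$(w_k,\lambda_k)$ for $k\ne0$, and by \eqref{eq:dependency} it vanishes at
$(w_0,\lambda_0)$.  Since $x$ is arbitrary, $\Psi_{w_0}$ is invariant under
translation by $2\lambda_0\otimes g$.  As $p$ is odd, the lemma follows.
\end{proof}

\subsection{The algebraic obstruction}
Algebraic functions are multivalued, so rigidity does not apply to them directly.
We replace them by their formal Taylor expansions.

\begin{theorem}\label{thm:obstruction}
A matroid that violates a rigid test system is not algebraic over any field.
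\end{theorem}
\begin{proof}
Suppose that such a matroid has a representation over $K$ in $L$, where both
fields are algebraically closed.  Apply Lemma~\ref{lem:coordinates} to each of
the two geometries.  It shows that $K$ has characteristic $p$, and it gives
$\F_p$-linear maps $a:V\to L$ and $b:W\to L$ that represent them.

The field $F=K(a(V))$ is a rational function field in $\dim V$ variables.  By
(N1), every $b(w)$ is algebraic over $F$.  After composing $b$ with a power of
Frobenius, we may assume that every $b(w)$ lies in the separable closure $F_s$ of
$F$.  Put $F_k=K(a(H_k))$.  By (N2), $b(w_k)$ is algebraic over $F_k$ exactly when
$k\ne0$.

Let $G'=F_s[[t]]$ and $G=tF_s[[t]]$.  For $x\in\Hom(V,G)$, the substitution
$a(v)\mapsto a(v)+x(v)$ defines a $K$-algebra homomorphism $F\to G'$.  By Hensel's
lemma it has a unique extension
\[
  \sigma_x:F_s\to F_s[[t]]
\]
that is congruent to the identity modulo $t$.  In particular, $\sigma_0$ is the
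inclusion.  Define $\Psi_w(x)=\sigma_x(b(w))$, which is linear in $w$.

Let $k\ne0$, and let $P$ be the minimal polynomial of $b(w_k)$ over $F_k$.  Since
$F$ is purely transcendental over $F_k$, the polynomial $P$ remains irreducible
over $F$, and so it is separable.  Thus $\Psi_{w_k}(x)$ is the unique root of
$\sigma_x(P)$ that is congruent to $b(w_k)$ modulo $t$.  The polynomial
$\sigma_x(P)$ depends only on the restriction of $x$ to $H_k$.  Hence
$\Psi_{w_k}$ is invariant under $\lambda_k\otimes G$.

Rigidity now shows that $\sigma=\sigma_{\lambda_0\otimes t}$ fixes $b(w_0)$.  It
also fixes $F_0$.  Choose $v$ with $\lambda_0(v)=1$ and put $y=a(v)$, so that
$F=F_0(y)$ and $\sigma(y)=y+t$.  There is a nonzero polynomial $Q\in F_0[Y,X]$
with $Q(y,b(w_0))=0$.  Applying $\sigma$ gives $Q(y+t,b(w_0))=0$.  Therefore
$Q(Y,b(w_0))$ is the zero polynomial in $Y$.  Some coefficient of $Q$ is then a
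nonzero element of $F_0[X]$ that vanishes at $b(w_0)$.  Thus $b(w_0)$ is
algebraic over $F_0$, a contradiction.
\end{proof}

\subsection{Lifting the law}
The Abelian entropy cone $\Abl_E$ is the closed convex cone generated by the
entropy vectors of coset variables in finite Abelian groups \cite{Khazaei}.
Passing to annihilators, these vectors are the functions
\[
  g(S)=\log|U_S|,\qquad U_S=\sum_{e\in S}U_e,
\]
where the $U_e$ are subgroups of a finite Abelian group $A$.  Direct products add
such functions.  Hence every point of $\Abl_E$ is a limit of functions $g/t$ with
$t>0$.

\begin{proposition}[Error propagation]\label{prop:lift}
Let $r$ be the rank function of a matroid on $E$ that violates a test system.
There is a constant $C$ such that, for all $g$ as above and all $t>0$,
\[
  t\le C\max_{S\subseteq E}|g(S)-t\,r(S)|.
\]
In particular, $r\notin\Abl_E$.
\end{proposition}
\begin{proof}
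Denote the maximum by $\varepsilon$.  Implied constants depend only on the test
system.  Call a group or an index \emph{small} if the logarithm of its size is
$O(\varepsilon)$.  Write $U\lesssim U'$ if $|U:U\cap U'|$ is small, and
$U\approx U'$ if this holds in both directions.

As in \cite[Sec.~III]{Khazaei}, the logarithms of these indices are subadditive
along chains and under sums and intersections.  Hence boundedly many such
operations preserve $\lesssim$.  If $e$ is in the closure of $S$, then
$U_e\lesssim U_S$.  Subgroups attached to two distinct points of one geometry have
small intersection.

\emph{Coordinates.}  Let $\PG(\F_p^n)$ be one of the two geometries.  Write
$U_i=U_{[e_i]}$ and $U_{1i}=U_{[e_1-e_i]}$, and put
\[
 T_0=\Bigl\{u\in\prod_{i=1}^nU_i:\ u_1-u_i\in U_{1i}\text{ for all }i\ge2\Bigr\}.
\]
The map $u\mapsto u_1$ has kernel $\prod_{i\ge2}(U_i\cap U_{1i})$, which is small.
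Its image is $U_1\cap\bigcap_{i\ge2}(U_i+U_{1i})\approx U_1$.  Thus
$\log|T_0|=t+O(\varepsilon)$.

For $i\ge2$ the maps $u\mapsto u_i$ and $u\mapsto u_1-u_i$ also have small
kernels, because on these kernels $u_1$ lies in $U_1\cap U_{1i}$ and in
$U_1\cap U_i$, respectively.  So their images are $\approx U_i$ and
$\approx U_{1i}$.  Define
\[
  a:\Z^n\otimes T_0\to A,\qquad a(v\otimes u)=\sum_iv_iu_i.
\]
Both the domain and the image of $a$ have logarithmic order $nt+O(\varepsilon)$,
so $\ker a$ is small.

We have shown that $a(v\otimes T_0)\approx U_{[v]}$ for $v=e_i$ and $v=e_1-e_i$.
This property passes to a vector $v$ constructed from vectors $v_1,\ldots,v_4$
that have it.  Indeed, both subgroups are $\lesssim$ the subgroup
\[
  (U_{[v_1]}+U_{[v_2]})\cap(U_{[v_3]}+U_{[v_4]}),
\]
and all three have logarithmic order $t+O(\varepsilon)$.  So the property holds
for the finitely many vectors of Lemma~\ref{lem:generation}.

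For $v=e_1-pe_2$ it gives $a(e_2\otimes pT_0)\lesssim a(e_1\otimes T_0)$.  Since
$\ker a$ is small, $pT_0$ is small.  The $p$-torsion subgroup $T$ of $T_0$ has
index $|pT_0|$, so we may replace $T_0$ by $T$.

Applying this to both geometries, we obtain $\F_p$-spaces $T,T'$ and
homomorphisms $a:V\otimes T\to A$ and $b:W\otimes T'\to A$ with small kernels,
such that $a(v\otimes T)\approx U_{[v]}$ and $b(w\otimes T')\approx U_{[w]}$ for
all nonzero $v$ and $w$.

\emph{The law.}  By (N1), $D=b^{-1}(\im a)$ has small index.  Choose a linear map
$\theta:W\otimes T'\to V\otimes T$ with $a\theta=b$ on $D$.  For $k\ne0$,
condition (N2) gives $b(w_k\otimes T')\lesssim a(H_k\otimes T)$.  Hence
\[
  \theta(w_k\otimes u)\in H_k\otimes T+\ker a
\]
for all $u$ in a subgroup of small index in $T'$.  The map $\theta_k$ of
\eqref{eq:thetak} therefore has small image.

By \eqref{eq:dependency}, $\theta_0$ has small image too.  On a subgroup of small
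index in $T'$ we thus have $w_0\otimes u\in D$ and
$\theta(w_0\otimes u)\in H_0\otimes T$.  Consequently
$U_{[w_0]}\lesssim U_{\PG(H_0)}$.  By (N2), the logarithm of the corresponding
index is at least $t-2\varepsilon$.  Hence $t=O(\varepsilon)$.
\end{proof}

\section{An Algebraic Matroid Whose Dual Violates the Law}\label{sec:witness}
From now on we use the test systems of Section~\ref{sec:systems}.

\subsection{The polynomial map}
\begin{proposition}\label{prop:map}
There is a polynomial map $\Phi_0:W\to V_0$ of degree $p$, defined over $\F_p$,
that satisfies the polynomial identities
\begin{equation}\label{eq:increment}
 \lambda_k\Phi_0(x+sw_k)-\lambda_k\Phi_0(x)=
 \begin{cases}0,&k\ne0,\\ s^p,&k=0.\end{cases}
\end{equation}
\end{proposition}
\begin{proof}
For $p=2$, define the six coordinates of $\Phi_0$ by
\begin{align*}
 \rho_1\Phi_0&=x_1x_2, &\gamma_1\Phi_0&=x_2(x_1+x_3),\\
 \rho_2\Phi_0&=x_1x_4+x_2x_3, &\gamma_2\Phi_0&=x_1(x_2+x_4),\\
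 \rho_3\Phi_0&=0, &\gamma_3\Phi_0&=(x_1+x_2)(x_1+x_3).
\end{align*}
Table~\ref{tab:two} lists the nine sums $\lambda_{ij}\Phi_0$.  Except in the row
$(1,3)$, each is a product of linear forms that vanish at $w_{ij}$.  In the row
$(1,3)$ the term $x_3(x_1+x_2)$ is of this kind, and $x_1^2$ contributes $s^2$.

For odd $p$, put
\[
  f(x)=x_1\,(x_1^{p-1}-x_2^{p-1})\,(x_1^{p-1}-x_3^{p-1}).
\]
This form has degree $2p-1$.  It satisfies $f(w_0)=1$ and $f(w_k)=0$ for $k\ne0$.
Let $\Phi_0(x)$ be the coefficient of $\tau^{p-1}$ in $f(x+\tau y)$.  It is a form
of degree $p-1$ in $y$, with coefficients of degree $p$ in $x$.

Fix $k$ and write $f(x+\tau w_k)=\sum_{j=0}^{2p-1}c_j\tau^j$.  Then
$c_{p-1}=\lambda_k\Phi_0(x)$ and $c_{2p-1}=f(w_k)$.  Replacing $\tau$ by $s+\tau$
gives
\[
 \lambda_k\Phi_0(x+sw_k)=\sum_{j=p-1}^{2p-1}\binom{j}{p-1}c_j\,s^{\,j-p+1}.
\]
By Lucas's theorem, the binomial coefficient is $1$ modulo $p$ for $j=p-1$ and
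$j=2p-1$, and it is $0$ for the other values of $j$.  The right side is therefore
$\lambda_k\Phi_0(x)+s^pf(w_k)$.
\end{proof}

\begin{table}[t]
\centering
\caption{The test system and the quadratic map for $p=2$.}
\label{tab:two}
\begin{tabular}{c c l}
\toprule
$(i,j)$ & $w_{ij}$ & $\lambda_{ij}\Phi_0(x)$\\
\midrule
$(1,1)$ & $(1,0,0,0)$ & $x_2x_3$\\
$(1,2)$ & $(0,1,0,0)$ & $x_1x_4$\\
$(1,3)$ & $(1,1,0,0)$ & $x_1^2+x_3(x_1+x_2)$\\
$(2,1)$ & $(0,0,1,0)$ & $x_1(x_2+x_4)$\\
$(2,2)$ & $(0,0,0,1)$ & $x_2(x_1+x_3)$\\
$(2,3)$ & $(0,0,1,1)$ & $x_1(x_1+x_2+x_3+x_4)$\\
$(3,1)$ & $(1,0,1,0)$ & $x_2(x_1+x_3)$\\
$(3,2)$ & $(0,1,0,1)$ & $x_1(x_2+x_4)$\\
$(3,3)$ & $(1,1,1,1)$ & $(x_1+x_2)(x_1+x_3)$\\
\bottomrule
\end{tabular}
\end{table}

The case $p=2$ is modeled on the van Kampen obstruction to the planarity of
$K_{3,3}$.  The binomial computation for odd $p$ is the one that underlies the
Cartier operator.

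\subsection{The matroid}
Put $\Phi(x)=(\Phi_0(x),x)$.  This is an injective polynomial map $W\to V$, and
$\lambda_k\Phi=\lambda_k\Phi_0$.  Let $E=\PG(V)\sqcup\PG(W)$, and identify each
point with a fixed representative vector.  In the affine space with coordinates
$\alpha_v$ for $v\in\PG(V)$ and $\beta_w$ for $w\in\PG(W)$, let $\mathcal X$ be the
variety
\begin{equation}\label{eq:variety}
  \sum_{v\in\PG(V)}\alpha_v\,v=\Phi\Bigl(\sum_{w\in\PG(W)}\beta_w\,w\Bigr).
\end{equation}
Choose a basis of $V$ inside $\PG(V)$.  Equation \eqref{eq:variety} expresses the
corresponding coordinates as polynomials over $\F_p$, of degree at most $p$, in
the remaining ones.  Thus $\mathcal X$ is an affine space of dimension
$|E|-\dim V$.

Let $M_p$ be the algebraic matroid of the coordinate functions on $\mathcal X$.
The rank of a set of coordinates is the dimension of the corresponding projection
of $\mathcal X$, and extending the ground field does not change it.  This proves
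Theorem~\ref{thm:main}(a).

Let $(\alpha,\beta)$ be a generic point of $\mathcal X$, with coordinates in an
algebraically closed field $\Omega$, and put $x=\sum_w\beta_ww$.  For
$S\subseteq E$, let $V_S$ and $W_S$ be the $\Omega$-spans of $S\cap\PG(V)$ and
$S\cap\PG(W)$.  Define
\[
  Y_S=\{h\in W_S:\Phi(x+h)-\Phi(x)\in V_S\}.
\]

\begin{lemma}[Dual rank]\label{lem:dual-rank}
The rank function of $M_p^*$ is
\begin{equation}\label{eq:dual-rank}
  r^*(S)=\dim V_S+\dim W_S-\dim Y_S.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal X_S$ be the set of $\Omega$-points of $\mathcal X$ that agree with
$(\alpha,\beta)$ outside $S$.  It is the generic fiber of the projection to the
coordinates in $E\setminus S$.  Its dimension is therefore $r(E)-r(E\setminus S)$,
and \eqref{eq:dual} gives $r^*(S)=|S|-\dim\mathcal X_S$.

A point of $\mathcal X_S$ has the form $(\alpha+\alpha',\beta+\beta')$, where
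$\alpha'$ and $\beta'$ are supported on $S$ and
\[
  \sum_v\alpha_v'v=\Phi(x+h)-\Phi(x),\qquad h=\sum_w\beta_w'w.
\]
Sending this point to $h$ maps $\mathcal X_S$ onto $Y_S$.  Each fiber of this map
is an affine space of dimension $|S|-\dim V_S-\dim W_S$.  Formula
\eqref{eq:dual-rank} follows.
\end{proof}

\subsection{The rank-one violation}
If $S\subseteq\PG(V)$, then $Y_S=\{0\}$.  The same holds if $S\subseteq\PG(W)$,
because $\Phi$ is injective.  For $S=E$ we have $Y_S=W_S$, so $r^*(E)=\dim V$.
Thus $M_p^*$ satisfies (N1).

Now take $S=\PG(H_k)\cup\{[w_k]\}$.  By \eqref{eq:increment}, $Y_S$ is the whole
line $\Omega w_k$ when $k\ne0$, and it is $\{0\}$ when $k=0$.  Hence
\[
  r^*(S)-r^*(\PG(H_k))=\begin{cases}0,&k\ne0,\\ 1,&k=0,\end{cases}
\]
which is (N2).  So $M_p^*$ violates the test system, which is rigid by
Lemmas~\ref{lem:rigid-two} and~\ref{lem:rigid-odd}.
Theorem~\ref{thm:obstruction} gives part (b) of Theorem~\ref{thm:main}, and
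Proposition~\ref{prop:lift} gives $r^*\notin\Abl_E$.

It remains to show that the rank function $r$ of $M_p$ is also outside $\Abl_E$.
For a function $g$ arising from subgroups $U_e\le A$, consider the coordinates of
a uniform element of the kernel of the sum map $\bigoplus_eU_e\to A$.  They form
an Abelian tuple with entropy vector
\[
  g^*(S)=\sum_{e\in S}g(\{e\})+g(E\setminus S)-g(E).
\]
The linear map $g\mapsto g^*$ therefore preserves $\Abl_E$.  Every element of
$M_p^*$ lies in a circuit, so $M_p$ has no loops, and this map sends $r$ to $r^*$.
Hence $r\notin\Abl_E$.  This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}
Algebraic matroids over a field are closed under duality exactly when the field
has characteristic zero.  The counterexamples also separate algebraic from
Abelian rank functions.  By Theorem~\ref{thm:main}(c) and hyperplane separation,
for every $p$ there is a homogeneous linear inequality that holds for all Abelian
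tuples, hence for all subspace arrangements over finite fields, and that fails
for an algebraic matroid of characteristic $p$.

The failure in \eqref{eq:increment} is purely inseparable.  The increment $s^p$
has zero derivative, so every tangent map of $\Phi$ obeys the law.  This is why
the linearization argument of characteristic zero does not detect it.

Our matroids are large.  The corank of $M_p$ is $10$ for $p=2$ and
$p(p+1)/2+3$ for odd $p$, and the ground set contains a full projective geometry
of that rank.  We have made no attempt to reduce it.  We do not know whether a
single matroid can serve for all primes.  We have also not determined whether
$M_p^*$ is almost entropic, since the proof of Theorem~\ref{thm:obstruction} uses
exact additive coordinates.

\begin{thebibliography}{99}

\bibitem{Welsh}
D.~J.~A. Welsh, \emph{Matroid Theory}. London: Academic Press, 1976.

\bibitem{Oxley}
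J.~Oxley, \emph{Matroid Theory}, 2nd~ed. Oxford: Oxford Univ. Press, 2011.

\bibitem{Ingleton}
A.~W. Ingleton, ``Representation of matroids,'' in \emph{Combinatorial
Mathematics and its Applications}. London: Academic Press, 1971, pp.~149--167.

\bibitem{IngletonMain}
A.~W. Ingleton and R.~A. Main, ``Non-algebraic matroids exist,'' \emph{Bull.
London Math. Soc.}, vol.~7, pp.~144--146, 1975.

\bibitem{AlfterHochstattler}
M.~Alfter and W.~Hochst\"attler, ``On pseudomodular matroids and adjoints,''
\emph{Discrete Appl. Math.}, vol.~60, pp.~3--11, 1995.

\bibitem{BCD}
G.~P. Bollen, D.~Cartwright, and J.~Draisma, ``Matroids over one-dimensional
groups,'' \emph{Int. Math. Res. Not.}, vol.~2022, no.~3, pp.~2298--2336, 2022.

\bibitem{Kaced}
T.~Kaced, ``Information inequalities are not closed under polymatroid duality,''
\emph{IEEE Trans. Inf. Theory}, vol.~64, no.~6, pp.~4379--4381, 2018.

\bibitem{Csirmaz}
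L.~Csirmaz, ``Secret sharing and duality,'' \emph{J. Math. Cryptol.}, vol.~15,
pp.~157--173, 2021.

\bibitem{Matus}
F.~Mat\'u\v{s}, ``Algebraic matroids are almost entropic,'' \emph{Proc. Amer.
Math. Soc.}, vol.~152, pp.~1--6, 2024.

\bibitem{LarsonLe}
M.~Larson and T.~Le, preprint on duals of algebraic matroids, 2026 (cited from
memory; not verified).

\bibitem{Khazaei}
S.~Khazaei, ``Separating Abelian and homomorphic entropy cones,''
arXiv:2608.09543, 2026.

\bibitem{PalfySzabo}
P.~P. P\'alfy and C.~Szab\'o, ``An identity for subgroup lattices of Abelian
groups,'' \emph{Algebra Universalis}, vol.~33, pp.~191--195, 1995.

\bibitem{Paajanen}
P.~Paajanen, ``Finite $p$-groups, entropy vectors, and the Ingleton inequality
for nilpotent groups,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~7,
pp.~3821--3824, 2014.

\bibitem{EH}
D.~M. Evans and E.~Hrushovski, ``Projective planes in algebraically closed
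fields,'' \emph{Proc. London Math. Soc.}, vol.~62, no.~1, pp.~1--24, 1991.

\end{thebibliography}

\end{document}
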